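# A Polynomial Time Algorithm for Multicut with Few Terminals when the Graph Avoids a 2-Apex Minor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minor-closed graph classes on which edge-weighted Multiway Cut and Multicut can be solved in polynomial time for every fixed number $k$ of terminals. Call a graph *2-apex* if deleting at most two vertices makes it planar. If the class misses some 2-apex graph, both problems can be solved in $n^{O(k^2)}$ time. Otherwise both are NP-hard already for $k=3$. This extends the algorithms of Dahlhaus et al. [SIAM J. Comput., 1994] for planar graphs and of Colin de Verdière [Algorithmica, 2017] for graphs of bounded genus.

## 1 Introduction

Many cut problems become easier on planar graphs, because a cut in the graph is a system of curves in the dual. Algorithms built on this duality often extend to any fixed surface. Whether they extend to graphs excluding a fixed minor is more delicate. For example, Max Cut is polynomial on planar graphs but NP-hard once a single vertex is added [1]. For counting perfect matchings, the boundary among minor-closed classes was found only recently [20].

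A central cut problem is Multicut. Its input is an $n$-vertex graph $G$ with edge weights $w$, a set $T$ of $k$ *terminals*, and a list of terminal pairs. The task is to delete edges of minimum total weight so that every listed pair is disconnected. Multiway Cut is the case in which all pairs are listed.

Dahlhaus, Johnson, Papadimitriou, Seymour and Yannakakis [5] proved that Multiway Cut is NP-hard for $k=3$, but polynomial on planar graphs for every fixed $k$. Klein and Marx [16] improved the planar running time to $2^{O(k)}n^{O(\sqrt k)}$, and Marx [17] showed that the planar problem is W[1]-hard. Colin de Verdière [4] solved Multicut in polynomial time for fixed $k$ and fixed genus. Other work treats terminals on few faces [3, 18] and planar graphs with a few additional edges [15].

All these algorithms search for the dual of the solution on a surface. This raises the question of which minor-closed classes admit a polynomial time algorithm for every fixed $k$. To our knowledge, the answer was unknown even for three terminals in a planar graph with one additional vertex.

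**Apices and Vortices.** A graph is *$t$-apex* if deleting at most $t$ vertices makes it planar. By the structure theorem of Robertson and Seymour, minor-free graphs differ from graphs on surfaces in three ways. They are glued along small separators. They contain apex vertices, which may have neighbors all over the surface. They also contain vortices, which are non-planar parts of bounded pathwidth attached along a face. With an apex or a vortex, the dual of an optimal cut can branch at arbitrarily many places. One can then no longer guess its shape, as is done in [4, 5].

### Our Result

**Theorem 1.** *For every 2-apex graph $H$, Multicut with $k$ terminals can be solved in $n^{O_H(k^2)}$ time on $H$-minor-free graphs.*

**Theorem 2.** *Multiway Cut with three terminals is NP-hard on 2-apex graphs.*

A minor-closed class either contains all 2-apex graphs or excludes one as a minor. Hence, assuming P $\neq$ NP, either problem is polynomial on the class for every fixed $k$ **if and only if the class does not contain all 2-apex graphs**. In particular, both problems are polynomial on $K_6$-minor-free graphs for every fixed $k$, and NP-hard on $K_7$-minor-free graphs for $k=3$.

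Weights are given in binary, and the proof of Theorem 2 uses exponentially large weights. We leave open the complexity on 2-apex graphs with unit weights.

### Our Approach

We start from the way Groenland, Nederlof and Koana [14] lifted the one-face Steiner tree algorithm of Erickson, Monma and Veinott [11] to a class defined by an excluded rooted minor. They replace whatever lies behind a small separator by a *virtual edge* with a table of costs. They then order the roots along a cycle, and merge partial solutions as Dreyfus and Wagner [6] do, keeping only those that cover an interval of the cycle.

We apply this scheme to the dual of a cut. Our roots are the vertices close to a vortex or to a vertex with a prescribed label. We order them along closed walks and show that an optimal solution can be assembled from partial solutions that each cover few intervals.

Two separately computed partial solutions may overlap. This is harmless for Steiner trees, but here the cost of the apex edges depends on which vertices the curves enclose. We therefore move the apex costs onto the other edges with a maximum flow, and we *add* partial solutions as integer vectors. A rounding lemma (Lemma 8) turns the sum into a cut that is no more expensive. This step needs the apex costs to favor a single label, and Theorem 2 shows that this restriction is necessary.

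Several ingredients have precedents. Chen and Wu [3] used dual Steiner trees for terminals on one face. Park and Phillips [19] turned enclosed vertex weights into directed edge costs. Homology constraints for cuts appear in [2]. Fiorini, Joret, Weltge and Yuditsky [12] combined homology with dynamic programming along vortices for the stable set problem.

## 2 Preliminaries

We write $[k]=\{1,\dots,k\}$, and $[\![\cdot]\!]$ for the indicator of a statement. Weights are non-negative integers. Running times suppress a factor polynomial in their bit length.

A *labeling* is a map $\ell$ from a set of vertices to $[k]$. Its cost $\operatorname{cut}(\ell)$ is the total weight of the edges whose ends have different labels. Labeling the components that remain after a multicut gives the following.

**Observation 3.** *The optimum of a Multicut instance is the minimum of $\operatorname{cut}(\ell)$ over all labelings of $G$ that give different labels to the two terminals of each listed pair.*

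We can try all $k^k$ labelings $\tau$ of $T$. It therefore suffices to find a cheapest extension of a given $\tau$.

A graph $J$ is an *$h$-piece* if there is a set $A$ of at most $h$ vertices such that $J-A=J_0\cup J_1\cup\dots\cup J_s$, where $s\le h$ and the following hold.

- **(P1)** $J_0$ is embedded in a surface of Euler genus at most $h$, and every triangle of $J_0$ bounds a face that is a disc.
- **(P2)** The *vortices* $J_1,\dots,J_s$ are vertex-disjoint, and they correspond to disjoint closed discs in the surface. The drawing of $J_0$ meets the disc of $J_i$ exactly in the vertices $v_1,\dots,v_q$ of $V(J_0)\cap V(J_i)$. These *boundary vertices* lie in this order on the boundary of the disc. The graph $J_i$ has a path decomposition $\beta(v_1),\dots,\beta(v_q)$ with $v_j\in\beta(v_j)$ and $|\beta(v_j)|\le h$.
- **(P3)** At most one vertex of $A$, the *major apex*, has a neighbor that lies neither in $A$ nor in a vortex.

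The graph $J_0$ may be empty, in which case $V(J)=A$. By Euler's formula and (P2), an $h$-piece is $O(h)$-degenerate. In particular its cliques have size $O(h)$.

Dvořák and Thomas refined the structure theorem by showing that excluding a $t$-apex graph leaves at most $t-1$ major apices. We use the case $t=2$.

**Theorem 4** ([8]). *For every 2-apex graph $H$ there is an $h$ such that every $H$-minor-free graph $G$ has a tree decomposition with the following property. Each bag is the vertex set of an $h$-piece that contains the subgraph of $G$ induced by the bag, and in which the intersection with each adjacent bag is a clique. The decomposition and the structure of the pieces can be computed in polynomial time.*

**Lemma 5** ([9], see also [7]). *A connected graph of Euler genus at most $h$ and radius $\rho$ has treewidth $O_h(\rho)$.*

## 3 Finding closed walks passing through the roots

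In this section we confine the irregular part of a piece to a set of roots, and then order these roots.

A *layout* consists of a connected simple graph $\Gamma$, cellularly embedded in a surface of Euler genus at most $h$, a non-empty set $Z_0\subseteq V(\Gamma)$, and a set $D(r)$ for every root $r$. The *roots* are the vertices at distance at most 2 from $Z_0$, and we denote their set by $R$. We fix a breadth-first forest on $R$ with one tree for each vertex of $Z_0$. The sets $D(r)$ may contain elements outside $\Gamma$. With $W=\bigcup_{r\in R}D(r)$, we require:

- **(L1)** $D(r)$ has size $O_h(1)$ and contains $r$ and the parent of $r$, if there is one. Moreover, $W\cap V(\Gamma)=R$.
- **(L2)** For each $u\in W$, the *holders* $\{r\in R:u\in D(r)\}$ induce a connected subgraph of $\Gamma$.

**Lemma 6.** *Let $J$ be an $h$-piece, and let $Z\subseteq V(J)$ contain a vertex of $J_0$. In polynomial time one can find a layout in which $V(\Gamma)$ consists of $V(J_0)$ and at most $h$ new vertices, $Z_0$ consists of the new vertices and $Z\cap V(J_0)$, and $W$ consists of $R$ and the vertices of the vortices. Moreover, every clique $S$ of $J$ has one of two types:*

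*(a) $S\setminus A\subseteq D(r)$ for some root $r$;*

*(b) $S\setminus A$ contains a non-root and is a vertex, an edge or a triangular face of $\Gamma$, and $S$ contains no vertex of $A$ other than the major apex.*

*Proof.* Inside each vortex disc, join consecutive boundary vertices unless they are already adjacent in $J_0$, and add a new vertex adjacent to all boundary vertices. Add edges between components until the graph is connected. Then replace every face that is not a disc by discs, which does not increase the genus. This gives $\Gamma$. All boundary vertices are roots. A triangle of $J_0$ without boundary vertices still bounds a face.

Let $W$ be as in the statement. Orient the subgraph of $\Gamma\cup J_1\cup\dots\cup J_s$ induced by $W$ acyclically, with out-degrees $O(h)$. For a root that is not a boundary vertex, put $\beta(r)=\{r\}$. Let $D(r)$ consist of $\beta(r)$, the out-neighbors of the vertices in $\beta(r)$, and the parent of $r$. Then (L1) holds.

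For (L2), note that $I(u)=\{r:u\in\beta(r)\}$ is non-empty and connected in $\Gamma$. The holders of $u$ are $I(u)$, the sets $I(u')$ for the in-neighbors $u'$ of $u$, and the children of $u$. If $u'u$ is a vortex edge, then $I(u')$ meets $I(u)$. Otherwise $u'\in I(u')$ and $u\in I(u)$ are adjacent in $\Gamma$. Finally, any child of $u$ is adjacent to $u\in I(u)$. This proves (L2).

Let $S$ be a clique. If $S\subseteq A$, it has type (a). If $S\setminus A$ is a non-empty subset of $W$, it has a source $u$ in the orientation, and (a) holds for every $r\in I(u)$.

Otherwise $S$ contains a vertex $v\in V(J_0)\setminus R$. This vertex is neither in a vortex nor adjacent to a vortex vertex. So $S\setminus A$ is a clique of $J_0$ without boundary vertices, and by (P3) only the major apex can lie in $S\cap A$. Suppose $v$ lies in a $K_4$ of $J_0$. By (P1) its four triangles bound faces, and these faces make up the whole surface. Then $J_0=K_4$ and $v\in R$, a contradiction. Hence $|S\setminus A|\le3$ and (b) holds. ∎

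From now on we assume that $\Gamma$ has at least two vertices. Otherwise there is only one set $D(r)$, and the problem in Section 4 is solved by trying all its labelings.

The *cells* of a layout are the edges and the triangular faces of $\Gamma$. A cell is *free* unless it is an edge of the forest. Let $B$ be the incidence graph of $V(\Gamma)$ and the cells. We embed $B$ cellularly by subdividing every edge of $\Gamma$ and drawing a star in every triangular face. A *corner* is an angle between two consecutive edges of $B$ at a vertex of $\Gamma$. The two cells at the other ends of these edges are the cells of the corner.

We extend $B$ to a graph $B^+$ on the same surface. First join the two cells of every corner by an edge. Then put a new vertex in every face of $B$, and join it to the cells on that face.

**Lemma 7.** *In polynomial time one can number the roots $r_1,\dots,r_p$, tree by tree, so that the following holds. Whenever $r_j$ and $r_{j+1}$ lie in the same tree, there is a connected set $U_j\subseteq V(B^+)$ that contains both and consists of roots and cells adjacent to roots. No vertex lies in more than 12 of these sets.*

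*Proof.* A thin neighborhood of a tree of the forest is a disc. Its boundary passes once through every corner at a vertex of the tree. Two consecutive corners along this boundary share a cell, so the corresponding edges of $B^+$ form a closed walk.

Number the roots of the tree in the order of their first corners on this walk. Let $U_j$ consist of $r_j$, $r_{j+1}$, and the cells of all corners from the first corner of $r_j$ to the first corner of $r_{j+1}$. This set is connected. Each root and each corner is used for at most two sets, and each cell belongs to at most six corners. ∎

## 4 Description of the algorithm

Section 4.1 defines the problem that we solve at each bag, together with a reduced form of it. Section 4.2 solves reduced instances by dynamic programming, and Section 4.3 gives the reduction. Section 4.4 proves Theorem 1.

### 4.1 Virtual edges

An instance of Virtual Edge Cut consists of an $h$-piece $J$, a set $Z$ with $A\subseteq Z\subseteq V(J)$, a labeling $\zeta$ of $Z$, and a family of virtual edges. A *virtual edge* $e$ consists of

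- a clique $S_e$ of $J$,
- a weighted graph $G_e$ with $V(G_e)\cap V(J)=S_e$, and
- a table that lists, for every labeling of $S_e$, a cheapest extension to $G_e$ and its cost.

The graphs $G_e$ are edge-disjoint and share no vertex outside $J$. The edges of $J$ itself carry no weight. The task is to extend $\zeta$ to all vertices at minimum total cost.

Reduced instances use a modified cost. A *tilt* of a weighted graph assigns to every edge $uv$ integers $\varphi(u,v)=-\varphi(v,u)$ with $|\varphi(u,v)|\le w_{uv}$. Put $\operatorname{div}(v)=\sum_u\varphi(v,u)$. Every function $y$ on the vertices satisfies
$$\sum_{uv}\varphi(u,v)\big(y(u)-y(v)\big)=\sum_v y(v)\operatorname{div}(v),\tag{1}$$
where the left sum has one term per edge. For a map $x$ from the vertices to $\mathbb Z^k$, define
$$c(x)=\sum_{uv}\Big(\tfrac12 w_{uv}\,\|x(u)-x(v)\|_1-\varphi(u,v)\big(x_1(u)-x_1(v)\big)\Big).\tag{2}$$
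The function $c$ is subadditive, and it does not change when a constant vector is added to $x$.

We identify label $i$ with the unit vector $\mathbf 1_i$. For a labeling $\ell$, every term of (2) is then non-negative, and (1) gives
$$c(\ell)=\operatorname{cut}(\ell)-\sum_{v:\,\ell(v)=1}\operatorname{div}(v).\tag{3}$$

A *reduced instance* consists of the following.

- A layout, and a labeling $\zeta$ of $Z_0$.
- For each root $r$, a function $g_r$ from the labelings of $D(r)$ to $\mathbb Z\cup\{\infty\}$.
- For each free cell $P$, a weighted graph $G_P$ with a tilt. It contains the vertices of $P$, and its edges and its other vertices are private to it. In the union $\widehat G$ of $V(\Gamma)$ and these graphs, we require $\operatorname{div}(v)\ge0$ for all $v\notin R$.
- For each free cell $P$ and each labeling $\mu$ of its vertices, an extension $\widehat\mu$ to $G_P$ that minimizes $c_P$, the part of (2) coming from $G_P$.

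The task is to extend $\zeta$ to a labeling $\ell$ of $W\cup V(\widehat G)$ that minimizes
$$\sum_{r\in R}g_r(\ell|_{D(r)})+c(\ell).\tag{4}$$
We assume that the minimum is finite.

The next lemma shows that nothing is gained by using integer vectors in place of labels.

**Lemma 8.** *Let $x\colon V(\widehat G)\to\mathbb Z^k$ be such that the entries of every $x(v)$ sum to 1, and $x(r)$ is a unit vector for every root $r$. Let $\ell(v)$ be the smallest $i$ with $x_i(v)\ge1$. Then $\ell$ agrees with $x$ on $R$, and $c(\ell)\le c(x)$.*

*Proof.* The first assertion is clear. Write $x_1=y+a-b$, where
$$y=[\![x_1\ge1]\!],\qquad a=\max(x_1-1,0),\qquad b=\max(-x_1,0).$$
For an edge $uv$, let $d=\frac12\|x(u)-x(v)\|_1$. The entries of $x(u)-x(v)$ sum to zero, so $d$ is an integer and $d\ge|x_1(u)-x_1(v)|$. We claim that
$$d\ge[\![\ell(u)\ne\ell(v)]\!]+|a(u)-a(v)|.$$

- If both labels are 1, the right side equals $|x_1(u)-x_1(v)|$.
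- If only $u$ has label 1, the right side equals $x_1(u)$, and $x_1(v)\le0$. The case of $v$ is symmetric.
- If neither label is 1, then $a(u)=a(v)=0$, and different labels imply $x(u)\ne x(v)$.

This proves the claim. Substituting it into (2), and applying (1) to $b$, we get
$$c(x)\ge c(\ell)+\sum_{uv}\Big(w_{uv}|a(u)-a(v)|-\varphi(u,v)\big(a(u)-a(v)\big)\Big)+\sum_v b(v)\operatorname{div}(v).$$
The first sum is non-negative because $|\varphi|\le w$. The second is non-negative because $b$ vanishes on $R$ and $\operatorname{div}\ge0$ elsewhere. ∎

### 4.2 Dynamic programming over intervals of roots

**Lemma 9.** *Let $z=|Z_0|$ and $N=|V(B)|+k$. A reduced instance can be solved in $N^{O_h(kz)}$ time, up to a factor polynomial in its size.*

*Proof.* We first choose some directed walks in $B$, which we call *test walks*.

- Take the boundary walk of every face, in either direction.
- Add at most $h$ cycles so that the closed test walks span the cycle space of $B$ over $\mathbb Q$.
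- Fix $o\in Z_0$, and add a path from $o$ to every other vertex of $Z_0$.

The second step is possible for the following reason. The dual of $B$ is connected, so any proper subset of the face boundaries is linearly independent. By Euler's formula, the face boundaries therefore span a subspace of codimension at most $h$.

**Atoms.** Solutions will be assembled from two kinds of *atoms*.

- A *root atom* $(r,\mu)$ consists of a root $r$ and a labeling $\mu$ of $D(r)$ that agrees with $\zeta$ and has $g_r(\mu)<\infty$. It costs $g_r(\mu)$. It *acts on* the forest edge from $r$ to its parent, if there is one.
- A *cell atom* $(P,\mu)$ consists of a free cell $P$ and a labeling $\mu$ of its vertices. It costs $c_P(\widehat\mu)$ and *acts on* $P$.

Every atom gets an integer vector, and we define a target vector $\mathbf t$. There are three kinds of coordinates, and entries that are not mentioned are zero.

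1. *Order coordinates* $0,\dots,p$. With the numbering of Lemma 7, an atom of $r_j$ has $-1$ in coordinate $j-1$ and $+1$ in coordinate $j$. The target has $-1$ in coordinate $0$ and $+1$ in coordinate $p$.
2. *Label coordinates* $(u,i)\in W\times[k]$. Suppose $u$ has $m_u$ holders, and distinguish one of them. An atom $(r,\mu)$ of the distinguished holder has $m_u-1$ in coordinate $(u,\mu(u))$. An atom $(r,\mu)$ of any other holder has $-1$ in coordinate $(u,\mu(u))$.
3. *Walk coordinates*, a block of $k$ for each test walk. Suppose an atom with labeling $\mu$ acts on $P$. Each passage $u,P,v$ of the walk adds $\mathbf 1_{\mu(v)}-\mathbf 1_{\mu(u)}$ to this block of the atom's vector. In the block of the path from $o$ to $o'$, the target is $\mathbf 1_{\zeta(o')}-\mathbf 1_{\zeta(o)}$.

A multiset of atoms is *complete* if its vectors sum to $\mathbf t$. A free cell may be used any number of times.

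**Claim 10.** *From a complete multiset one can compute a solution whose cost (4) is at most the total cost of the atoms.*

*Proof.* The order coordinates force exactly one atom for every root. The label coordinates then force all holders of an element to give it the same label. So the root atoms define a labeling $\lambda$ of $W$ that extends $\zeta$.

Give each edge of $B$, directed from a cell $P$ to a vertex $v$, the value $\sum\mathbf 1_{\mu(v)}$, summed over the atoms acting on $P$. Give the reverse direction the opposite value. These values sum to zero along every closed test walk, and hence along every closed walk. Thus there is a map $x\colon V(B)\to\mathbb Z^k$ with $x(o)=\mathbf 1_{\zeta(o)}$ and
$$x(v)=x(P)+\sum_{\text{atoms acting on }P}\mathbf 1_{\mu(v)}\qquad\text{for every vertex $v$ of every cell $P$.}$$

Vertices of a common cell have the same sum of entries, so this sum is 1 throughout $V(\Gamma)$. The test paths show that $x$ agrees with $\lambda$ on $Z_0$. Exactly one atom acts on each forest edge, so this agreement propagates to all of $R$.

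For a private vertex $v$ of $G_P$, put $x(v)=x(P)+\sum\mathbf 1_{\widehat\mu(v)}$, summed over the same atoms. Its entries also sum to 1. On $G_P$, the map $x$ is a constant plus the sum of the labelings $\widehat\mu$. Hence $c_P(x)\le\sum c_P(\widehat\mu)$. Summing over $P$ shows that $c(x)$ is at most the cost of the cell atoms. The labeling given by Lemma 8, together with $\lambda$, is the required solution. ◁

For the converse, choose an optimal solution $\ell$ with as few bichromatic edges of $\Gamma$ as possible. A *patch* is a maximal connected monochromatic set of vertices in $\Gamma-R$.

**Claim 11.** *After all patches are contracted, every vertex of $\Gamma$ is at distance at most 4 from $Z_0$.*

*Proof.* Suppose that a maximal connected monochromatic set $K$ of $\Gamma$ has label $i\ne1$ and contains no root. Let $j$ be the label of a neighbor of $K$. Change $i$ to $j$ on $K$, and also on the private vertices of every $G_P$ whose cell meets $K$.

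The vertices of a cell are pairwise adjacent. So in each affected graph $G_P$, every occurrence of $i$ becomes $j$, and no new edge is cut. The labels on $W$ are unchanged, and the set labeled 1 can only gain non-roots. By (3), the cost does not increase. But $\Gamma$ now has fewer bichromatic edges, a contradiction.

It follows that every patch with a label other than 1 is adjacent to a root. As $\Gamma$ is connected, every patch with label 1 is adjacent to a root or to a patch with another label. Roots are at distance at most 2 from $Z_0$, and the claim follows. ◁

Let $\mathcal A$ consist of the atoms obtained by restricting $\ell$ to every set $D(r)$, and to every free cell on which $\ell$ is not constant. The cost of $\mathcal A$ is at most the optimum, because $c_P(\ell)\ge0$ for the omitted cells.

The set $\mathcal A$ is also complete. This is clear for the order and label coordinates. For the walk coordinates, note that constant cell atoms have the zero vector. After adding them, exactly one atom acts on each cell, and the sum along each test walk telescopes to its target.

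**Claim 12.** *There is a binary tree with leaf set $\mathcal A$ such that, at every node, the sum of the vectors below it has at most $\omega=O_h(kz)$ non-zero entries.*

*Proof.* Obtain $M$ from $B^+$ by contracting each patch together with the cells whose vertices all lie in it. Roots, cells adjacent to roots, non-constant cells and face vertices are left untouched. By Claim 11, every vertex of $M$ is at distance at most 10 from $Z_0$. As $M$ is connected, it has radius $O(z)$. By Lemma 5 it has treewidth $O_h(z)$.

Call a coordinate *local* if it is a label coordinate, belongs to the walk around a face, or is an order coordinate $j$ with $r_j$ and $r_{j+1}$ in the same tree. The target is zero in all local coordinates. There are $O_h(kz)$ other coordinates.

Place each atom of $\mathcal A$ at its root or cell in $M$. To each local coordinate we assign a connected *territory* in $M$, which contains the places of all atoms of $\mathcal A$ that are non-zero in that coordinate.

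- For an order coordinate $j$, take the set $U_j$ of Lemma 7.
- For a label coordinate $(u,i)$, take the holders of $u$ and the cells that are edges between two holders. This set is connected by (L2).
- For a coordinate of a face of $B$, take the vertex of that face and the cells on the face on which an atom of $\mathcal A$ acts. For each forest edge among these cells, also take its child end.

Every vertex of $M$ lies in $O_h(k)$ territories. This follows from Lemma 7, from (L1), and from the fact that a cell lies on at most three faces.

Take a rooted tree decomposition of $M$ of width $O_h(z)$. By copying bags, we may assume that each node has at most two children, and that each atom has its own leaf whose bag contains its place.

Suppose that the atoms below some node have a non-zero sum in a local coordinate. The total in this coordinate is zero, so it is non-zero both for an atom below the node and for an atom elsewhere. Its territory is connected, and therefore meets the bag of the node. This happens for only $O_h(kz)$ coordinates. Deleting subtrees without atoms and suppressing nodes with one child gives the required tree. ◁

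The order coordinates of such a sum are non-zero exactly at the ends of the maximal intervals of $r_1,\dots,r_p$ that its atoms cover. So every partial solution in Claim 12 covers only $O_h(kz)$ intervals of roots.

**The table.** We have $|\mathcal A|\le N$, and the entries of an atom have absolute value at most $3N$. Call a vector *small* if it has at most $\omega$ non-zero entries, each of absolute value at most $3N^2$.

For a small vector $\mathbf v$, let $\mathsf{DP}[\mathbf v,1]$ be the least cost of an atom with vector $\mathbf v$, or $\infty$ if there is none. For $2\le s\le N$, let
$$\mathsf{DP}[\mathbf v,s]=\min\big(\mathsf{DP}[\mathbf v',s']+\mathsf{DP}[\mathbf v-\mathbf v',s-s']\big),$$
where the minimum is over $1\le s'<s$ and all $\mathbf v'$ for which $\mathbf v'$ and $\mathbf v-\mathbf v'$ are small.

By Claim 12, $\min_s\mathsf{DP}[\mathbf t,s]$ is at most the cost of $\mathcal A$, and hence at most the optimum. Backtracking gives a complete multiset of that cost, which Claim 10 turns into an optimal solution.

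**Running time.** There are $O_h(kN)$ coordinates, and hence $N^{O_h(kz)}$ small vectors. There are $k^{O_h(1)}N$ atoms. The table is filled in time polynomial in these numbers. ∎

### 4.3 Preprocessing

We now remove the apices.

**Lemma 13.** *Virtual Edge Cut reduces in polynomial time to at most $k$ reduced instances with $|Z_0|\le|Z|+h+1$ and $|V(B)|=O_h(|V(J)|)$.*

*Proof.* If $J_0$ is empty, then $V(J)=Z$ and the answer can be read from the tables. Otherwise add a vertex of $J_0$ to $Z$, trying all labels for it, and apply Lemma 6.

Let $\alpha$ be the major apex, or a new isolated vertex with any label if there is none. Rename the labels so that $\zeta(\alpha)=1$, and give label 1 to the new vertices of $\Gamma$.

Assign each virtual edge of type (a) to a root $r$ with $S_e\setminus A\subseteq D(r)$. Assign each virtual edge of type (b) to a cell containing $S_e\setminus A$. This cell contains a non-root, so it is free. Let $G^\circ_P$ be the union of $\alpha$, the vertices of $P$, and the graphs $G_e$ assigned to $P$. Let $G^\circ$ be the union of $\alpha$, $V(\Gamma)$ and all graphs $G_P^\circ$.

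Compute an integral maximum flow $\varphi$ from $\alpha$ to $R$ in $G^\circ$, with the weights as capacities. This is a tilt, and we write $c^\circ$ and $\operatorname{div}^\circ$ for its cost and divergence. Let $X$ be the set of vertices reachable from $\alpha$ in the residual graph. Then $X\cap R=\emptyset$, and every edge leaving $X$ is saturated outwards.

Obtain $G_P$ from $G_P^\circ$ by deleting $\alpha$ and all edges with an end in $X$. In $\widehat G$, the remaining vertices of $X$ are isolated. Every other non-root has divergence equal to the flow it received from $X$, which is non-negative, as required.

Put $g_r(\mu)=\infty$ if $\mu$ contradicts $\zeta$. This enforces all prescribed labels outside $A$, since $Z\setminus A\subseteq W$. Otherwise let $g_r(\mu)$ be $\operatorname{div}^\circ(r)\,[\![\mu(r)=1]\!]$ plus the table costs, under $\mu$ and $\zeta$, of the virtual edges assigned to $r$.

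Consider a solution $\ell$ of the original instance that is extended optimally inside the virtual edges of type (a). By (3) and flow conservation, its cost is
$$\operatorname{div}^\circ(\alpha)+\sum_{r\in R}g_r(\ell|_{D(r)})+c^\circ(\ell).$$

Let $\ell^X$ arise from $\ell$ by giving label 1 to all of $X$. Under $\ell^X$, every edge with an end in $X$ contributes zero to $c^\circ$. All terms of $c^\circ$ are non-negative on labelings, so
$$c(\ell)=c^\circ(\ell^X)\le c^\circ(\ell).\tag{5}$$
The set $X$ avoids $W$. Therefore the two optima differ by the constant $\operatorname{div}^\circ(\alpha)$, and if $\ell$ is optimal for the reduced instance, then $\ell^X$ gives an optimal solution of the original one.

It remains to compute the extensions $\widehat\mu$. Relation (5) also holds within each $G_P^\circ$, and $c_P$ does not depend on the labels of $X$. So it suffices to minimize $c^\circ$ on $G_P^\circ$ over the extensions of $\mu^X$, with $\alpha$ labeled 1. The flow is conserved at the private vertices of $G_P^\circ$. By (3), $c^\circ$ and $\operatorname{cut}$ differ by a constant on these extensions. A minimizer is thus obtained by combining table entries of the virtual edges assigned to $P$. ∎

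### 4.4 Our algorithm

*Proof of Theorem 1.* By Observation 3, we may fix a labeling $\tau$ of the terminals. Compute the decomposition of Theorem 4 and root it. Assign each edge of $G$ to one bag containing both its ends.

For a node $t$, let $G_t$ consist of the vertices of the bags in its subtree and the edges assigned to these bags. Let $S_t$ be the intersection of its bag with the parent bag, which is empty at the top node. Working upwards, we compute for every labeling of $S_t$ a cheapest extension to $G_t$ that agrees with $\tau$ on the terminals of $G_t-S_t$. The entry of the top node is the answer.

Call a child $t'$ of $t$ *heavy* if $G_{t'}-S_{t'}$ contains a terminal. There are at most $k$ heavy children. Let $Z$ be the union of the set $A$ of the piece at $t$, the set $S_t$, the terminals in the bag, and the sets $S_{t'}$ of the heavy children. Then $|Z|=O_h(k)$.

We try every labeling $\zeta$ of $Z$ that agrees with $\tau$ on the terminals of $Z\setminus S_t$. Given $\zeta$, each heavy child contributes a known table entry. Every other child $t'$ is a virtual edge with clique $S_{t'}$ and graph $G_{t'}$, and its table is already known. Every edge assigned to the bag of $t$ is also a virtual edge, consisting of just that edge.

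We solve this instance of Virtual Edge Cut by Lemmas 13 and 9 and add the entries of the heavy children. For each labeling of $S_t$, we keep the best result over all $\zeta$ that extend it. This is correct because the graphs of different children share no edges and meet only in the bag of $t$.

**Runtime analysis.** There are $k^k$ choices of $\tau$, polynomially many nodes, and $k^{O_h(k)}$ choices of $\zeta$ at each node. Each reduced instance has $z=O_h(k)$ and $N=O_h(n)$, so it takes $n^{O_h(k^2)}$ time. Since $k\le n$ and $h$ depends only on $H$, the total time is $n^{O_H(k^2)}$. ∎

## 5 Hardness with two apices

With two apex terminals, labels 1 and 2 are available everywhere. We show that label 3 can be carried across an edge of a planar graph without interrupting the information that travels along this edge. The six label pairs used below come from the three-terminal gadget of [5], and the final encoding of independent sets follows Barahona [1].

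*Proof of Theorem 2.* We reduce from Maximum Independent Set on a connected plane graph $F$ with $m\ge1$ edges, which is NP-hard [13].

Order the faces $f_0,\dots,f_s$ so that each $f_i$ with $i\ge1$ shares an edge $e_i$ with an earlier face. Call that earlier face the *supplier* of $e_i$. Let $e_{s+1},\dots,e_m$ be the remaining edges, each with an arbitrary incident face as its supplier.

Put a vertex $p_f$ in each face $f$. The terminals are two new vertices $t_1,t_2$ and the vertex $t_3=p_{f_0}$, and $t_i$ has label $i$. Replace each edge $uv$ of $F$ by a path $u=z_0,z_1,\dots,z_9,v$. The two labels in column $j$ of the following table are *allowed* for $z_j$.

| $j$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 |
|---|---|---|---|---|---|---|---|---|---|---|
| first row | 1 | 1 | 2 | 2 | 3 | 3 | 1 | 1 | 2 | 2 |
| second row | 2 | 3 | 3 | 1 | 1 | 2 | 2 | 3 | 3 | 1 |

Columns $j$ and $j+1$ share exactly one label $\gamma_j$, and it appears in the same row of both. For this path, the *sources* of the labels $1,2,3$ are $t_1,t_2,p_f$, where $f$ is the supplier of the edge.

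We add weighted edges in *levels*. The first level joins every vertex of $F$ to $t_1$ and to $t_2$ with weight 1. Then, for $i=1,\dots,m$ in turn, the path of $e_i$ gets the following levels.

- **(A)** Join each of $z_1,\dots,z_9$ to the sources of its two allowed labels, with weight 1.
- **(B)** For $j=0,\dots,8$, give $z_jz_{j+1}$ weight 2. Also join each of $z_j$ and $z_{j+1}$ to the source of its allowed label other than $\gamma_j$, with weight 1.
- **(C)** If $i\le s$, join $p_{f_i}$ to $z_1,z_2,z_4,z_5$ with weight 1.

The last level gives weight 1 to the edge $z_9v$ of every path, and joins every vertex $v$ of $F$ to $t_2$ with weight $\deg_F(v)-1$.

Let $\Lambda$ be one more than the sum of all these weights, and let $L$ be the number of levels. Multiply the weights of the $j$-th level by $\Lambda^{L-j}$, and merge parallel edges by adding their weights. The resulting weights have polynomially many bits. A labeling is optimal exactly when it minimizes the costs of the levels lexicographically. Deleting $t_1$ and $t_2$ leaves a planar graph, since each $p_f$ is then adjacent only to vertices on the boundary of $f$.

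The first level is minimized exactly when all vertices of $F$ have labels in $\{1,2\}$. We claim that the labelings that remain optimal after the levels of $e_1,\dots,e_i$ are exactly those in which, in addition,

- the vertices $p_{f_0},\dots,p_{f_{\min(i,s)}}$ have label 3, and
- on each of the first $i$ paths, the labels of $z_0,\dots,z_9$ form a row of the table.

These conditions put no further restriction on the labels of $V(F)$.

We prove the claim by induction on $i$. When $e_i$ is reached, the vertex of its supplier has label 3, and its vertices $z_1,\dots,z_9$ are still unrestricted. So level (A) is minimized exactly when they all have allowed labels.

In level (B), index $j$ then contributes
$$2[\![\ell(z_j)\ne\ell(z_{j+1})]\!]+[\![\ell(z_j)=\gamma_j]\!]+[\![\ell(z_{j+1})=\gamma_j]\!].$$
This equals 2 if the two labels come from the same row, and 3 otherwise. So the path follows the row selected by $\ell(u)$.

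In either row, the vertices $z_1,z_2,z_4,z_5$ carry the labels $1,2,3,3$ in some order. Hence level (C) costs 2 if the so far unrestricted vertex $p_{f_i}$ gets label 3, and it costs 3 otherwise. This proves the claim.

Finally, $z_9$ has the label in $\{1,2\}$ opposite to that of $u$. So $z_9v$ is cut exactly when $\ell(u)=\ell(v)$. Let $S$ be the set of vertices of $F$ with label 1, and let $e(S)$ be the number of edges of $F$ inside $S$. The last level costs
$$\Big(m-\sum_{v\in S}\deg_F(v)+2e(S)\Big)+\sum_{v\in S}\big(\deg_F(v)-1\big)=m-|S|+2e(S).$$
Every set $S$ contains an independent set of size at least $|S|-e(S)$. The minimum of this expression is therefore $m$ minus the independence number of $F$. It equals the weight of an optimal multiway cut modulo $\Lambda$, which completes the reduction. ∎

## References

[1] F. Barahona. On the computational complexity of Ising spin glass models. *J. Phys. A*, 1982.

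[2] E. W. Chambers, J. Erickson, and A. Nayyeri. Minimum cuts and shortest homologous cycles. *SoCG*, 2009.

[3] D. Z. Chen and X. Wu. Efficient algorithms for $k$-terminal cuts on planar graphs. *Algorithmica*, 2004.

[4] É. Colin de Verdière. Multicuts in planar and bounded-genus graphs with bounded number of terminals. *Algorithmica*, 2017.

[5] E. Dahlhaus, D. S. Johnson, C. H. Papadimitriou, P. D. Seymour, and M. Yannakakis. The complexity of multiterminal cuts. *SIAM J. Comput.*, 1994.

[6] S. E. Dreyfus and R. A. Wagner. The Steiner problem in graphs. *Networks*, 1971.

[7] V. Dujmović, P. Morin, and D. R. Wood. Layered separators in minor-closed graph classes with applications. *J. Combin. Theory Ser. B*, 2017.

[8] Z. Dvořák and R. Thomas. List-coloring apex-minor-free graphs. arXiv:1401.1399.

[9] D. Eppstein. Diameter and treewidth in minor-closed graph families. *Algorithmica*, 2000.

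[11] R. E. Erickson, C. L. Monma, and A. F. Veinott. Send-and-split method for minimum-concave-cost network flows. *Math. Oper. Res.*, 1987.

[12] S. Fiorini, G. Joret, S. Weltge, and Y. Yuditsky. Integer programs with bounded subdeterminants and two nonzeros per row. *FOCS*, 2021.

[13] M. R. Garey, D. S. Johnson, and L. Stockmeyer. Some simplified NP-complete graph problems. *Theoret. Comput. Sci.*, 1976.

[14] C. Groenland, J. Nederlof, and T. Koana. A polynomial time algorithm for Steiner tree when terminals avoid a rooted $K_4$-minor. *IPEC*, 2024.

[15] F. Hörsch and D. Marx. Multicut problems in almost-planar graphs: the dependency of complexity on the demand pattern. *ESA*, 2025.

[16] P. N. Klein and D. Marx. Solving planar $k$-terminal cut in $O(n^{c\sqrt k})$ time. *ICALP*, 2012.

[17] D. Marx. A tight lower bound for planar multiway cut with fixed number of terminals. *ICALP*, 2012.

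[18] S. Pandey and E. J. van Leeuwen. Planar multiway cut with terminals on few faces. *SODA*, 2022.

[19] J. K. Park and C. A. Phillips. Finding minimum-quotient cuts in planar graphs. *STOC*, 1993.

[20] D. M. Thilikos and S. Wiederrecht. Killing a vortex. *FOCS*, 2022.
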